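\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\G}{\Gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\mat}{\mathrm{mat}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}

\title{Abelian extensions and the rate of operator norm stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a finitely presented residually finite group is stable in the operator norm with a linear rate if and only if it is virtually free. For every other such group, with relators of length at most $m$, and every $0<\ep\le 1/2$, there are unitary matrices which satisfy the relations to within $\ep$ and lie at distance at least $\sqrt\ep/5m$ from all representations. On infinite dimensional Hilbert space the same dichotomy holds for all finitely presented groups. The obstruction comes from extensions with abelian kernel: we prove that a finitely generated group $\G$ is virtually free if and only if $H^2(\G,\ell^\infty(Y,\R))=0$ for every countable $\G$-set $Y$.
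\end{abstract}
\maketitle

\section{Introduction}

Since the examples of Voiculescu \cite{Voi83} and Kazhdan \cite{Kaz}, cohomology has been the main source of almost representations that cannot be corrected in the operator norm. Dadarlat \cite{Dad} showed that even dimensional rational cohomology obstructs matricial stability for large classes of groups. Dadarlat and Glebe \cite{DG} used central extensions to show that no group with $H^2(\G,\R)\neq0$ is $C^*$-stable. These obstructions say nothing about a rationally acyclic group, and they leave room for stable groups that are far from free. For instance, the Klein bottle group and eleven other wallpaper groups are matricially stable \cite{ELP,ESS}.

Cohomology is also the main tool for proving stability. De Chiffre, Glebsky, Lubotzky and Thom \cite{DCGLT}, and then Lubotzky and Oppenheim \cite{LO}, deduced from the vanishing of $H^2$ that certain higher rank lattices are stable in the Schatten $p$-norms, $1<p<\infty$. Their method, defect diminishing, applies exactly when the rate of stability is linear \cite{GG}. In the operator norm it applies to virtually free groups. We prove that it applies to no other residually finite group.

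Let $\G=\langle S\mid R\rangle$ be a finite presentation with relators of length at most $m$, and let $\F$ be the free group on $S$. For a unital $C^*$-algebra $B$ and a homomorphism $\rho:\F\to U(B)$, put
\[
\df(\rho)=\max_{r\in R}\|\rho(r)-1\|,\qquad
\dist(\rho)=\inf_{\pi}\max_{s\in S}\|\rho(s)-\pi(s)\|,
\]
where $\pi$ ranges over the homomorphisms $\G\to U(B)$. The \emph{rate} $\delta_{\mathcal B}(\ep)$ for a class $\mathcal B$ of algebras is the supremum of $\dist(\rho)$ over all $B\in\mathcal B$ and all $\rho$ with $\df(\rho)\le\ep$. The group is $\mathcal B$-stable, in the local-to-local sense of \cite{DG}, if and only if $\delta_{\mathcal B}(\ep)\to0$ as $\ep\to0$. We write $\delta_\mat$ for the rate for matrix algebras.

\begin{theorem}\label{A}
Let $\G$ be finitely presented and residually finite.
\begin{enumerate}
\item If $\G$ is virtually free, then $\delta_\mat(\ep)=O(\ep)$.
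\item Otherwise $\delta_\mat(\ep)\ge\sqrt\ep/4m$ for all $0<\ep\le1/2$.
\end{enumerate}
\end{theorem}

Part (1) is routine; see \cite{ESS} for its qualitative form. Part (2) needs no assumption on the cohomology of $\G$, and its constant depends only on the length of the relators. Without residual finiteness we have the following.

\begin{theorem}\label{B}
Let $\G$ be finitely presented.
\begin{enumerate}
\item If $\G$ is not virtually free, then $\delta_{B(\ell^2)}(\ep)\ge\sqrt\ep/4m$ for all $0<\ep\le1/2$. Hence $\G$ is $C^*$-stable with a linear rate if and only if it is virtually free.
\item If $\liminf_{\ep\to0}\delta_\mat(\ep)/\sqrt\ep=0$, then the largest residually finite quotient of $\G$ is virtually free. If in addition $\G$ is MF, then $\G$ is virtually free.
\end{enumerate}
\end{theorem}

Our approach replaces the central extensions of \cite{DG} by extensions whose kernel is a space of bounded functions on a $\G$-set. The main point is that nontrivial extensions of this kind always exist.

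\begin{theorem}\label{C}
A finitely generated group $\G$ is virtually free if and only if $H^2(\G,\ell^\infty(Y,\R))=0$ for every countable $\G$-set $Y$.
\end{theorem}

When $Y$ is a point, the determinant used in \cite{DG} linearizes the stability problem exactly. For general $Y$ we pass to diagonal matrix entries. This linearizes the problem up to a quadratic error, which accounts for the square root. For isometries of $\ell^p$, $p\ne2$, there is no such error, and we obtain non-stability with no reference to a rate (Corollary~\ref{lp}). We do not decide which groups are $C^*$-stable when no rate is prescribed, nor whether the exponent $1/2$ is attained by a group. It is the optimal exponent for almost commuting self-adjoint matrices \cite{KS}.

For groups that are not hyperbolic one can take for $Y$ a union of free orbits. This is a form of the work of Gersten \cite{Ger} and Mineyev \cite{Min}, and our argument uses Ol'shanskii's thick polygons \cite{Ols}. For hyperbolic groups free orbits give nothing. A quasiconvex surface subgroup would suffice, but its existence is a well-known question of Gromov. We use instead an invariant random surface bounded by a sparse family of lines, and approximate it by quasiconvex free subgroups. Voiculescu's homotopy theorem \cite{Voi91} then transfers the obstruction to matrices.

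Several ideas are borrowed. Simplifying a surface by optimizing its Euler characteristic is familiar from \cite{Cal,Wil}. Dual spanning forests in random surfaces are used in \cite{AHNR}. Closing up invariant random trees to obtain free subgroups goes back to Bowen \cite{Bow}. Quasidiagonality is used to produce almost representations in \cite{Dad}.

Section~\ref{s2} fixes notation. Section~\ref{s3} constructs the random surfaces, and Section~\ref{s4} proves Theorem~\ref{C}. The applications to Hilbert space and to matrices occupy Sections~\ref{s5} and~\ref{s6}.

\section{Preliminaries}\label{s2}

\begin{proposition}\label{vf}
A finitely generated virtually free group has rate $O(\ep)$ for the class of all unital $C^*$-algebras.
\end{proposition}
\begin{proof}
The property does not depend on the finite presentation. Write $\G$ as the fundamental group of a finite graph of finite groups \cite{KPS}. By Kazhdan's averaging argument \cite{Kaz}, we may correct $\rho$ on each vertex group at a cost $O(\ep)$.

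Suppose that a unitary $u$ intertwines two representations $\pi,\pi'$ of a finite group up to $O(\ep)$. The unitary part of the average of $\pi'(x)u\pi(x)^{-1}$ is then an exact intertwiner within $O(\ep)$ of $u$. Use this with $u=1$ to conjugate the vertex representations successively along a maximal tree, and then use it to correct the stable letters.
\end{proof}

Let $\G$ be generated by a finite set $S$, and let $Y$ be a right $\G$-set. A \emph{cochain} is a bounded function $A:Y\times S\to\R$, and $\|A\|$ is its supremum norm. We extend $A$ to $Y\times\F$ by the rule $A(y,vw)=A(y,v)+A(yv,w)$. It is a \emph{$\G$-cocycle} if $A(y,w)=0$ whenever $w$ is trivial in $\G$. The formula
\[
(\rho_A(w)\xi)(y)=e^{iA(y,w)}\xi(yw)
\]
defines a unitary representation of $\F$ on $\ell^2(Y)$. For a finite presentation we put $\|dA\|=\sup_{y\in Y,\,r\in R}|A(y,r)|$, so that $\df(\rho_A)\le\|dA\|$.

The group $\G$ acts on the left on its Cayley graph, with word metric $d$, word length $|x|$ and closed balls $B(x,r)$. Paths may have stationary steps. A \emph{form} is a real antisymmetric function on the pairs $(x,y)$ with $d(x,y)\le1$. It is \emph{closed} if its sum along every closed path vanishes. Forms are paired with $1$-chains, where $[x,y]=-[y,x]$ and $[x,x]=0$. A bounded form invariant under a subgroup $\Lambda$ gives a cochain on $Y=\Lambda\backslash\G$, and every $\G$-cocycle on $Y$ comes from a closed invariant form.

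Given a $K$-Lipschitz function $\varphi$ on $\G$, a point $p$ and an integer $t\ge1$, put $\psi(x)=\max(0,1-d(p,x)/t)$ and
\begin{equation}\label{bump}
a(x,y)=\tfrac12(\psi(x)+\psi(y))(\varphi(y)-\varphi(x)).
\end{equation}
This form is supported in $B(p,t)$ and $\|a\|\le K$. Subtracting a constant from $\psi$ does not change the sum along a closed path. Therefore
\begin{equation}\label{curv}
|a(\gamma)|\le Kl^2/t\quad\text{for every closed path $\gamma$ of length $l$.}
\end{equation}

We shall use random collections of objects, each located at a point of $\G$, whose law is invariant under left translation. We call them \emph{invariant}, and we add independent randomness whenever a choice has to be made. The \emph{density} $\mu$ of a collection is the expected number of its objects located at $1$.

The mass transport principle \cite{AL} says that, under any invariant rule for sending mass, the mass sent and the mass received have equal densities. Thus densities do not depend on how the locations are assigned, and double counting is valid for them. An invariant graph of bounded degree has an invariant maximal independent set, chosen greedily from independent labels.

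\begin{lemma}\label{forest}
Let $\mathcal G$ be an invariant locally finite graph whose vertex set $V$ has finite density. Let $\nu(\mathcal G)$ be the density of its finite components.
\begin{enumerate}
\item[(a)] Let $W\subset V$ be invariant and meet every component. Let each vertex outside $W$ choose an edge to a vertex closer to $W$. The chosen edges have density $\mu(V)-\mu(W)$. They form a forest, said to be \emph{rooted at $W$}, whose trees are finite and contain one point of $W$ each. If $\nu(\mathcal G)=0$, then $W$ can have arbitrarily small density.
\item[(b)] If $\mathcal G'$ is obtained by adding an invariant set $E$ of edges, then $\nu(\mathcal G)\le\nu(\mathcal G')+\mu(E)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Send unit mass from each vertex to its root to see that the trees are finite. For the last assertion, select vertices independently with small probability.

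(b) Mark the infinite components of $\mathcal G$. Mark each finite one independently with probability $\theta$, and also mark one inside each finite component of $\mathcal G'$. Every unmarked component chooses an edge of $E$ leading to a component closer to the marked ones. These edges are distinct, so $\mu(E)\ge(1-\theta)\nu(\mathcal G)-\nu(\mathcal G')$. Let $\theta\to0$.
\end{proof}

\section{Surfaces bounded by random lines}\label{s3}

In this section $\G$ is hyperbolic and not virtually free. By accessibility \cite{Dun} it has a finitely generated one-ended subgroup $H$. This subgroup contains an element $g$ of infinite order, and $\langle g\rangle$ is undistorted in $\G$ \cite{GH}.

We take as generating set a large ball containing $g$, and fix an integer $K$ with $|n|\le K|g^n|$ for all $n$. The Rips $2$-complex $X$, obtained by filling all triangles of the Cayley graph, is simply connected and has a linear isoperimetric inequality \cite{BH}. So there is an integer $C_0$ with the following property. Every closed path of length $l\ge1$ bounds a triangulated disc with at most $C_0l$ triangles, whose vertices are labelled in $\G$ so that adjacent labels are at distance at most $1$. Degenerate triangles are allowed.

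The \emph{line} through $x$ is the chain $\ell_x=\sum_{n\in\Z}[xg^n,xg^{n+1}]$. Distinct lines are disjoint. Fix $0<\eta<1$, and let $\cL$ be the random set that contains each line independently with probability $\eta$.

\begin{definition}
A \emph{filling} of $\cL$ consists of the following data.
\begin{itemize}
\item A collection of triangles with numbered corners. The corners of each triangle are labelled by points of $\G$ at mutual distance at most $1$, and each label is used finitely often.
\item Gluings, respecting labels, of disjoint pairs of sides. The unglued sides must correspond bijectively, through their labels, to the edges of the lines in $\cL$.
\end{itemize}
A triangle is located at the label of its first corner.
\end{definition}

A filling is a surface $\Sigma$ with boundary. Its \emph{dual graph} has the triangles as vertices and the gluings as edges, so it has degree at most $3$. The two boundary sides at a point of a line are the two ends of a finite fan of triangles. Hence each line lies in a single component, and finite components have no boundary.

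We consider only fillings that are invariant jointly with $\cL$ and have a finite density $n_2$ of triangles. Let $n_0,n_1$ be the densities of vertices and edges, and $\nu$ the density of finite components. Put
\[
\chi=n_0-n_1+n_2,\qquad \Phi=2\nu-\chi .
\]
The boundary vertices and the boundary edges both have density $\eta$.

\begin{theorem}\label{surface}
There is an orientable filling $\Sigma$ whose dual graph contains an invariant forest $\cT$, the trees of which are spanning trees of the components of $\Sigma$.
\end{theorem}

One-endedness is used only in the first lemma.

\begin{lemma}
Fillings exist.
\end{lemma}
\begin{proof}
Consider possibly infinite chains on $X$ with coefficients in $\Z/2$. The boundary map from $2$-chains to $1$-chains is a continuous homomorphism of compact groups. By duality, its image is the annihilator of the finitely supported $1$-cocycles. Such a cocycle is the coboundary of a set $U\subset\G$ with finitely many edges leaving it. Since $H$ is one-ended, $U\cap xH$ is finite or cofinite in $xH$ for every $x$. So each line meets the cocycle an even number of times.

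It follows that the $2$-chains whose boundary is the sum of the lines in $\cL$ form a nonempty coset of a compact group. Choose one of them according to Haar measure. Number the corners of its triangles at random. At each edge of $X$ pair the incident sides uniformly at random, leaving one unpaired if the edge belongs to $\cL$.
\end{proof}

A \emph{piece} is a compact connected surface $P$ formed from finitely many triangles of $\Sigma$ by performing some of their gluings. \emph{Surgery} on $P$ replaces it by one disc for each of its $k$ boundary circles, using at most $C_0$ triangles per boundary side. The boundary sides of the discs inherit the remaining gluings. We perform surgery simultaneously on invariant families of pieces that have no triangles in common. Since the boundary circles and their identifications are unchanged, each piece contributes $k-\chi(P)$ to the change in $\chi$.

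For a finite set $P$ of triangles, let $\partial P$ be the set of its sides that are not glued to a side in $P$. Call $\Sigma$ \emph{reduced} if
\begin{equation}\label{red}
|P|\le2C_0|\partial P|\quad\text{for all finite $P$.}
\end{equation}
A reduced filling has no finite components, so it satisfies $\Phi=-\chi$.

\begin{lemma}\label{reduce}
For every filling $\Sigma$ there is a reduced filling $\Sigma'$ with $\Phi(\Sigma')\le\Phi(\Sigma)$.
\end{lemma}
\begin{proof}
Surgery does not increase $\Phi$. Indeed $\chi(P)\le2-k$, so each piece contributes at least $2(k-1)$ to the change in $\chi$. It contributes at most $k-1$ to the change in $\nu$. This is clear if $k=0$. If $k\ge1$, joining the $k$ discs by $k-1$ extra edges restores the old components, and Lemma~\ref{forest}(b) applies.

At step $j=1,2,\dots$, choose an invariant maximal disjoint family of connected sets of at most $j$ triangles that violate \eqref{red}. Perform surgery on these sets, taken with all their internal gluings. Each surgery inserts fewer than half as many triangles as it removes. Hence the triangles that are ever present have density at most $2n_2$.

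Almost surely, therefore, the process stabilizes near every point of $\G$, and $\chi$ converges by dominated convergence. By maximality the limit $\Sigma'$ is reduced. Finally $\Phi(\Sigma')=-\chi(\Sigma')\le\Phi(\Sigma)$, since $-\chi\le\Phi$ at every step.
\end{proof}

Let $W$ be an invariant set of vertices of $\Sigma$ that contains the boundary vertices and meets every component. Let $T$ be a forest in the $1$-skeleton rooted at $W$. Its edges are interior edges. Write $\Sigma_T$ for the dual graph with the edges crossing $T$ removed.

\begin{lemma}\label{parity}
Let $P$ be a set of triangles and $Z$ the set of edges having exactly one side in $P$. Suppose that $Z\subset T\cup N\cup\partial\Sigma$ for a set $N$ of edges. Then every edge of $Z\cap T$ lies on the path in $T$ from an endpoint of an edge of $N$ to $W$. In particular, $\Sigma_T$ has the same components as $\Sigma$.
\end{lemma}
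\begin{proof}
Let $e\in Z\cap T$, and let $U$ be the finite set of vertices whose path to $W$ uses $e$. Since $Z$ is a cycle modulo $2$, a second edge of $Z$ leaves $U$. It is not in $T$. It is not in $\partial\Sigma$ either, because $U\cap W=\emptyset$. So it is in $N$. For the last assertion, let $P$ be a component of $\Sigma_T$ and $N=\emptyset$.
\end{proof}

\begin{lemma}\label{area}
There are constants $C_1,C_2>0$ such that $n_2\le C_1\Phi+C_2\eta$ for every reduced filling.
\end{lemma}
\begin{proof}
Fix an integer $l$, and put $q=1+1/(6C_0)$. Call a triangle deep if no triangle within dual distance $l$ of it has a boundary side. By \eqref{red}, the dual balls $P_r$ about a deep triangle satisfy $|P_r|\le6C_0|P_{r+1}\setminus P_r|$ for $r<l$. Hence $|P_l|\ge q^l$.

Choose an invariant maximal family of deep triangles at mutual dual distance greater than $2l$. It has density at most $n_2q^{-l}$. Let $W$ consist of the boundary vertices and one vertex of each chosen triangle. Then $\mu(W)\le\eta+n_2q^{-l}$, and every vertex is within distance $2l+1$ of $W$. Take $T$ rooted at $W$. The edges of $\Sigma_T$ have density
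\[
n_1-\eta-(n_0-\mu(W))=n_2+\Phi-\eta+\mu(W).
\]

The components of $\Sigma_T$ are infinite by Lemma~\ref{parity}. Choose a forest in $\Sigma_T$ rooted at a set of density $\theta$, and let $N$ consist of the edges of $\Sigma$ crossed by the remaining edges of $\Sigma_T$. Then $\mu(N)\le\Phi+n_2q^{-l}+\theta$.

The trees of this dual forest partition the triangles into finite sets $P$. By Lemma~\ref{parity}, each side in $\partial P$ lies on $N$, on $\partial\Sigma$, or on one of the paths of length at most $2l+1$ from an endpoint of an edge of $N$ to $W$. Summing \eqref{red} over these sets gives
\[
n_2\le2C_0\big((8l+6)(\Phi+n_2q^{-l}+\theta)+\eta\big).
\]
Choose $l$ so that $2C_0(8l+6)q^{-l}\le1/2$, and let $\theta\to0$.
\end{proof}

By the last lemma and Lemma~\ref{reduce}, the infimum $\Phi_0$ of $\Phi$ over all fillings is finite.

A \emph{dual cycle} is a simple cycle in the dual graph, possibly of length $1$ or $2$. Call a dual cycle of length $l$ \emph{trivial} if the edges it crosses are exactly the edges leaving a set $U$ of interior vertices whose labels are within distance $2C_0l+1$ of the labels on the cycle. Such a set is finite, and triviality is a local condition.

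\begin{lemma}\label{short}
For each $L$ there is $C_L$ with the following property. If $\Sigma$ is reduced and $\Phi(\Sigma)\le\Phi_0+\theta$, then the nontrivial dual cycles of length at most $L$ have density at most $C_L\theta$.
\end{lemma}
\begin{proof}
Choose an invariant maximal family $\mathcal C$ of such cycles at mutual dual distance greater than $4C_0L+1$. It suffices to prove $\mu(\mathcal C)\le3\theta$.

Glue the triangles of a cycle in $\mathcal C$ along the edges that it crosses. The result is an annulus or a M\"obius band, whose total boundary length is the length of the cycle. The only other possibility is a disc around one vertex, and in that case the cycle would be trivial. Perform surgery on these bands. If $D\ge\mu(\mathcal C)$ is the density of the new discs, then $\chi$ increases by $D$.

We claim that every finite component $Q$ of the new surface contains at least three new discs. It contains at least one, since $\Sigma$ has no finite components. Suppose it contains at most two. By \eqref{red} it contains at most $4C_0L$ old triangles, so its discs come from a single cycle $c$, say of length $l$. They cannot be all the discs of $c$, for then $\Sigma$ would have a finite component.

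Thus the band of $c$ is an annulus, and $Q$ consists of one of its discs and at most $2C_0l$ old triangles. Let $U$ be the set of vertices of $\Sigma$ that lie in $Q$. They are interior vertices. Each edge crossed by $c$ joins the two boundary circles of the annulus, and so has exactly one endpoint in $U$. No other edge leaves $U$. Hence $c$ is trivial, a contradiction.

The new surface therefore has $\nu\le D/3$. So $\Phi$ has decreased by at least $D/3$, and $D\le3\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{surface}]
Take reduced fillings with $\Phi\to\Phi_0$. By Lemma~\ref{area} their densities $n_2$ are bounded. Record at each point of $\G$ the triangles located there, in random order, with their labels and gluings. The records range over a countable set, and the bound on $n_2$ makes their laws tight. A weak limit is a filling, and its density of triangles is finite by Fatou's lemma. By Lemma~\ref{short}, almost surely all its dual cycles are trivial. Discard the components without boundary, and call the result $\Sigma$.

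A trivial cycle is two-sided, since $U$ singles out one of its sides. Hence $\Sigma$ is orientable. Let $W$ be the set of boundary vertices, take $T$ rooted at $W$, and put $\cT=\Sigma_T$. By Lemma~\ref{parity}, $\cT$ has the same components as $\Sigma$. A cycle in $\cT$ would cross every edge leaving some nonempty set $U$ of interior vertices. But the path in $T$ from a point of $U$ to $W$ leaves $U$, and $\cT$ crosses no edge of $T$. So $\cT$ is a forest.
\end{proof}

\section{Abelian extensions}\label{s4}

We now construct forms that are almost closed but far from closed.

\begin{theorem}\label{key}
Let $\G$ be a group that is not virtually free, with a fixed finite generating set. There are constants $c,C>0$, integers $t_n\to\infty$, subgroups $\Lambda_n$ and $\Lambda_n$-invariant forms $A_n$, finitely supported modulo $\Lambda_n$, such that:
\begin{enumerate}
\item[(i)] $|A_n(\gamma)|\le Cl^2/t_n$ for every closed path $\gamma$ of length $l$;
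\item[(ii)] $\|A_n-\omega\|\ge c$ for every closed $\Lambda_n$-invariant form $\omega$;
\item[(iii)] either $\Lambda_n$ is trivial, or $\G$ is hyperbolic and $\Lambda_n$ is a finitely generated quasiconvex free subgroup.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof when $\G$ is not hyperbolic]
The thickness of a geodesic triangle is the largest distance from a vertex on one side to the union of the other two sides. Among the triangles of perimeter at most $N$, choose a triangle $xyz$ of maximal thickness $t$, attained at $p\in[x,y]$. Then $t\to\infty$ with $N$.

Let $x',y'\in[x,y]$ be the points at distance $2t$ on either side of $p$, or the endpoints $x,y$ if these are closer. Choose $x'',y''$ on the other two sides within $t$ of $x',y'$, with $x''=x$ if $x'=x$ and $y''=y$ if $y'=y$. The segments $[x',x'']$ and $[y',y'']$ stay at distance at least $t$ from $p$, and $d(x'',y'')\le6t$.

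If $x'',y''$ lie on the same side, join them along it. Otherwise, the triangle $x''y''z$ has perimeter at most $N$, and hence thickness at most $t$. Let $w\in[x'',z]$ be at distance $8t$ from $x''$. Then $w$ is within $t$ of a point $w'\in[y'',z]$, and $d(w,p)\ge5t$. If $[x'',z]$ is shorter than $8t$, take $w=w'=z$. Join $x''$ to $y''$ through $w$ and $w'$, along a path of length at most $8t+t+15t$.

In both cases $[x',y']$ extends to a closed path $\gamma$ of length at most $30t$, the rest of which stays at distance at least $t$ from $p$. Let $A$ be the form \eqref{bump} with $\varphi=d(x,\cdot)$. Then $A(\gamma)=t$, so $\|A-\omega\|\ge1/30$ for every closed form $\omega$. Property (i) is \eqref{curv}.
\end{proof}

\begin{proof}[Proof when $\G$ is hyperbolic]
We may use the generating set of Section~\ref{s3}, chosen to contain the given one. Indeed, suppose each new generator is a word of length at most $M$ in the old ones. A closed invariant form $\omega$ on the old graph extends to the new graph, and (i) gives
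\[
\|A-\omega\|_{\rm new}\le M\|A-\omega\|_{\rm old}+C(M+1)^2/t.
\]
So the conclusions pass to the restrictions of the forms. Fix an integer $t\ge1$.

\smallskip
\emph{Step 1: a form attached to a chain.}
Let $\beta$ be a possibly infinite $1$-chain. Call $p\in\G$ \emph{straight} for $\beta$ if $\beta$ agrees with $\epsilon_p\ell_p$ on the edges in $B(p,4t)$, for a sign $\epsilon_p$.

The function $\varphi(x)=\inf_n(n+Kd(x,g^n))$ is $K$-Lipschitz, and $\varphi(g^n)=n$. Let $a_1$ be the form \eqref{bump} for this function and the point $1$, and let $a_p$ be its translate by $p$. For straight $p$ we have
\begin{equation}\label{pair}
\epsilon_p\langle\beta,a_p\rangle=\sum_n\max(0,1-|g^n|/t)\ge t .
\end{equation}
Put $A_\beta=t^{-1}\sum_p\epsilon_pa_p$, where the sum is over the straight points.

Two straight points at distance at most $3t$ lie on the same line. Hence a set of diameter at most $t$ meets the supports of at most $7Kt$ summands. This gives $\|A_\beta\|\le7K^2$. Together with \eqref{curv}, it gives (i) with $C=7K^2$ for $l\le t$. For $l>t$, (i) follows from the bound on $\|A_\beta\|$.

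\smallskip
\emph{Step 2: making the trees quasigeodesic.}
Apply Theorem~\ref{surface} with $\eta=1/(4|B(1,4t)|)$. Orient the components of $\Sigma$ independently at random.

We pass to an invariant subforest of $\cT$. Delete each edge independently with probability $u>0$. Delete also all edges at triangles whose location carries more than $M$ triangles. Choose $\kappa>0$ so small that $|B(1,\kappa n)|(1-u)^n$ decays exponentially in $n$.

Call a surviving path of length $n$ distorted if the locations of its ends are at distance at most $\kappa n$. Two triangles are joined by at most one path. So the distorted paths of length $n$ have density at most
\[
M^2|B(1,\kappa n)|(1-u)^n .
\]
Delete the first edge of every distorted path of length $n\ge N$, and call the resulting forest $\cT'$. Choosing $u$ and $M$ first, then $\kappa$, then $N$, we can make the density of deleted edges arbitrarily small. Along every path in $\cT'$, the locations $x_i$ satisfy
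\begin{equation}\label{qg}
\kappa(|i-j|-N)\le d(x_i,x_j)\le2|i-j| .
\end{equation}

Call a glued side \emph{broken} if its two triangles lie in different trees of $\cT'$. These triangles are joined by a finite path in $\cT$, and the side is broken only if this path has lost an edge. The sides for which the path is longer than $k$ have density tending to $0$ with $k$. Since $\cT$ has degree at most $3$, a given edge lies on boundedly many paths of length at most $k$. So the density $\theta$ of broken sides can also be made arbitrarily small.

For a tree $Q$ of $\cT'$, let $\beta_Q$ be the sum of the oriented boundaries of its triangles, regarded as a chain on the Cayley graph. Glued sides that are not broken cancel. Thus the total mass $\sum_Q\sum_e|\beta_Q(e)|$ has density at most $\eta+\theta$.

Suppose that $p$ lies on a line of $\cL$, that no other line of $\cL$ meets $B(p,4t)$, and that no broken side meets $B(p,4Kt)$. The fans at the points $pg^n$, $|n|\le4Kt$, then lie in a single tree $Q$, and $p$ is straight for $\beta_Q$. Such points have density at least $3\eta/4-2\theta|B(1,4Kt)|$. We take $\theta$ so small that
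\begin{equation}\label{dens}
\mu\{(Q,p):p\text{ straight for }\beta_Q\}\ge\eta/2,\qquad \eta+\theta\le2\eta .
\end{equation}

\smallskip
\emph{Step 3: closing up.}
Up to translation, a tree $Q$ with its oriented triangles is described by marks from a finite set. A vertex records the positions of its corners relative to its location, and its orientation. A directed edge records the displacement $x^{-1}x'$ of the locations. The tree containing a typical triangle is a unimodular random rooted marked tree of bounded degree. It is therefore a local weak limit of finite marked graphs $G_j$ \cite{EL,BLS}.

By the local-to-global principle \cite[Ch.~3]{CDP}, there is $L$ such that any sequence in $\G$ satisfying \eqref{qg} for $|i-j|\le L$ is a quasigeodesic, with uniform constants. Delete from $G_j$ the vertices whose marked ball of radius $L$ has probability zero in the limit. This removes a vanishing proportion of the vertices. The marks now develop the universal cover of each component of $G_j$ into $\G$, and the developing maps are quasi-isometric embeddings with uniform constants.

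For any marked tree $Q$ developed with these constants, $\beta_Q$ is well defined. Let each straight point of $\beta_Q$ divide a unit mass equally among the triangles of $Q$ that contain it, and let $f_1(Q,v)$ be the mass received by the triangle $v$. Define $f_2(Q,v)$ in the same way, with each edge $e$ dividing the mass $|\beta_Q(e)|$. By the uniform quasi-isometry constants, $f_1$ and $f_2$ depend only on a marked ball of fixed radius about $v$.

By \eqref{dens}, $f_1-f_2/5$ has positive expectation in the limit. Hence, for large $j$, some component $G$ of $G_j$ satisfies
\begin{equation}\label{ratio}
\sum_{v\in G}f_1(\widetilde G,\tilde v)>\frac15\sum_{v\in G}f_2(\widetilde G,\tilde v),
\end{equation}
where $\tilde v$ is a lift of $v$ to the universal cover $\widetilde G$.

The developing map of $\widetilde G$ is equivariant for a homomorphism $\pi_1(G)\to\G$. Since it is a quasi-isometric embedding and $\pi_1(G)$ is free, this homomorphism is injective and its image $\Lambda$ is quasiconvex. The group $\Lambda$ is torsion-free, so it acts freely on the edges of the Cayley graph. The chain $\beta=\beta_{\widetilde G}$ is $\Lambda$-invariant and finitely supported modulo $\Lambda$. The two sums in \eqref{ratio} are the number $k$ of $\Lambda$-orbits of straight points and the $\ell^1$-norm $|\beta|$ of $\beta$ modulo $\Lambda$.

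Take $A=A_\beta$, and pair with $\beta$ modulo $\Lambda$. By \eqref{pair}, $\langle\beta,A\rangle\ge k$. Modulo $\Lambda$, the chain $\beta$ is a finite sum of boundaries of triangles. So $\langle\beta,\omega\rangle=0$ for every closed invariant form $\omega$. Therefore $\|A-\omega\|\ge k/|\beta|>1/5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
If $\G$ is virtually free, a transfer argument shows that $H^2(\G,V)=0$ for every $\R\G$-module $V$.

Otherwise put $Y_n=\Lambda_n\backslash\G$ and $Y=\bigsqcup_nY_n$. Choose words $w_x$ representing the elements $x\in\G$, with $w_s=s$ for the generators. Define
\[
\sigma(x,x')(y)=t_nA_n(y,w_xw_{x'}w_{xx'}^{-1}),\qquad y\in Y_n .
\]
By (i), each $\sigma(x,x')$ is a bounded function on $Y$. On $Y_n$, $\sigma$ is the coboundary of $x\mapsto t_nA_n(\cdot,w_x)$. So $\sigma$ is a $2$-cocycle with values in $\ell^\infty(Y,\R)$.

Suppose that $\sigma$ is the coboundary of some $b:\G\to\ell^\infty(Y,\R)$. Then $x\mapsto A_n(\cdot,w_x)-b(x)/t_n$ is a $1$-cocycle on $Y_n$. Its distance from $A_n$ on the generators tends to $0$, contrary to (ii).
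\end{proof}

\section{Non-stability on Hilbert space}\label{s5}

From now on $\G=\langle S\mid R\rangle$ is finitely presented. Fix $0<\ep\le1/2$, and put $\delta=\sqrt\ep/4m$.

\begin{definition}
A cochain $A$ on $Y$ is \emph{correctable} if there are
\begin{itemize}
\item a unitary representation $\rho$ of $\F$ on a Hilbert space $\mathcal H$, having $\rho_A$ as a direct summand, and
\item projections $P_k$ on $\mathcal H$ and homomorphisms $\rho_k:\F\to U(P_k\mathcal H)$,
\end{itemize}
such that $\dist(\rho_k)<\delta$ and $\rho_k(w)P_k\to\rho(w)$ strongly for all $w\in\F$.
\end{definition}

\begin{lemma}\label{linear}
Let $Y$ be a transitive $\G$-set. Suppose that every finitely supported cochain $A$ on $Y$ with $\|dA\|<\ep$ is correctable. Then every cochain $A$ on $Y$ is within $8\delta\|dA\|/\ep$ of a $\G$-cocycle.
\end{lemma}
\begin{proof}
We claim that if $\|dA\|<\ep$, then there is a cochain $D$ with
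\begin{equation}\label{half}
\|D\|\le2\delta,\qquad\|d(A+D)\|\le3\ep/8 .
\end{equation}

Suppose first that $A$ is finitely supported. There are representations of $\G$ of the form $\pi_k(s)=e^{ih_k(s)}\rho_k(s)$, with $h_k(s)$ self-adjoint and $\|h_k(s)\|\le2\delta$. Let $r=s_1^{\epsilon_1}\cdots s_l^{\epsilon_l}\in R$. Let $w_j$ be the prefix of $r$ of length $j-1$ if $\epsilon_j=1$, and of length $j$ if $\epsilon_j=-1$. Then
\[
\rho_k(r)^{-1}=\pi_k(r)\rho_k(r)^{-1}=\prod_{j=1}^le^{iz_j},\qquad
z_j=\epsilon_j\rho_k(w_j)h_k(s_j)\rho_k(w_j)^{-1}.
\]
Taylor's formula for $u\mapsto\prod_je^{iuz_j}$ gives
\begin{equation}\label{taylor}
\Big\|\rho_k(r)^{-1}-1-i\sum_jz_j\Big\|\le\tfrac12(2m\delta)^2=\ep/8 .
\end{equation}

Let $(e_y)$ be the standard basis of $\ell^2(Y)$. After passing to a subsequence, the limits $D(y,s)=\lim_k\langle h_k(s)P_ke_y,e_y\rangle$ exist. The vector $\rho_A(w)^{-1}e_y$ is a unimodular multiple of $e_{yw}$, and $D(y,r)=\sum_j\epsilon_jD(yw_j,s_j)$. Taking diagonal entries in \eqref{taylor} and passing to the limit, we obtain
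\[
|e^{-iA(y,r)}-1-iD(y,r)|\le\ep/8 .
\]
Hence $|A(y,r)+D(y,r)|\le\ep/8+\ep^2/2\le3\ep/8$.

For general $A$, fix $y_0\in Y$ and multiply $A(y,s)$ by $\max(0,1-d(y_0,y)/j)$, where $d$ is the distance in the Schreier graph. The resulting cochains $A^{(j)}$ are finitely supported and converge pointwise to $A$. They satisfy $\|dA^{(j)}\|\le\|dA\|+m^2\|A\|/j$. A pointwise cluster point of their corrections satisfies \eqref{half}. This proves the claim.

Apply the claim again to $2(A+D)$, and continue. The successive corrections to $A$ have norms at most $2\delta,\delta,\delta/2,\dots$, and the limit is a $\G$-cocycle within $4\delta$ of $A$. For arbitrary $A$ with $\|dA\|\ne0$, apply this to $\ep A/(2\|dA\|)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}(1)]
Take $\Lambda_n$ and $A_n$ from Theorem~\ref{key}. The sets $Y_n=\Lambda_n\backslash\G$ are infinite, since $\G$ is not virtually free. Suppose that $\delta_{B(\ell^2)}(\ep)<\delta$. Then every cochain $A$ on $Y_n$ with $\|dA\|<\ep$ is correctable, with $\rho_k=\rho=\rho_A$. Since $\|dA_n\|\to0$, Lemma~\ref{linear} contradicts Theorem~\ref{key}(ii). The last assertion follows from Proposition~\ref{vf}.
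\end{proof}

\begin{corollary}\label{lp}
Let $1\le p<\infty$, $p\ne2$, and let $\G$ be finitely presented and not virtually free. There are representations $\rho_n$ of $\F$ by invertible isometries of $\ell^p$ such that $\df(\rho_n)\to0$, but no isometric representations $\pi_n$ of $\G$ satisfy $\|\rho_n(s)-\pi_n(s)\|\to0$ for all $s\in S$.
\end{corollary}
\begin{proof}
Let $\rho_n=\rho_{A_n}$ act on $\ell^p(Y_n)$. Invertible isometries of $\ell^p$ are permutations with unimodular weights, and two of them at distance less than $1$ have the same permutation. So we would eventually have $\pi_n=\rho_{A_n+D_n}$ with $\|D_n\|\to0$. For $r\in R$, the numbers $(A_n+D_n)(y,r)$ lie in $2\pi\Z$ and tend to $0$ uniformly. Thus $A_n+D_n$ is eventually a cocycle, contrary to Theorem~\ref{key}(ii).
\end{proof}

\section{Matrix non-stability}\label{s6}

The subgroups $\Lambda_n$ are not known to be separable, so we cannot replace the sets $Y_n$ by finite $\G$-sets. We use instead that they are free and quasiconvex.

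Let $\bar\G$ be the largest residually finite quotient of $\G$. We regard $\bar\G$-sets as $\G$-sets. Let $\Pi$ be the direct sum of the regular representations of the finite quotients of $\G$. The regular representation $\lambda_{\bar\G}$ is weakly contained in $\Pi$.

We recall two facts about separable $C^*$-algebras.
\begin{itemize}
\item If $\phi_0,\phi_1:E\to E'$ are homotopic $*$-homomorphisms, $\phi_0$ is injective and $\phi_1(E)$ is quasidiagonal, then $E$ is quasidiagonal \cite{Voi91}, \cite[Proposition 7.3.5]{BO}.
\item In any faithful unital representation of a unital quasidiagonal algebra, on a separable space and with no nonzero compact operators in its range, there are asymptotically central finite rank projections increasing to $1$ \cite[Section 7.2]{BO}.
\end{itemize}

\begin{lemma}\label{qd}
Let $Y=\Lambda\backslash\bar\G$, where either $\Lambda$ is trivial, or $\bar\G$ is hyperbolic and $\Lambda$ is finitely generated, free and quasiconvex. Let $\omega$ be a $\G$-cocycle on $Y$. Then $\rho_\omega$ is a direct summand of a unitary representation $\Theta$ of $\G$ for which there are finite rank projections $P_k\nearrow1$ with $\|[P_k,\Theta(s)]\|\to0$, $s\in S$.
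\end{lemma}
\begin{proof}
Let $\tau(y)$ be a shortest element of the coset $y$, and put
\[
\alpha(y,s)=\tau(y)s\,\tau(ys)^{-1}\in\Lambda .
\]
The points $1$ and $\alpha(y,s)$ are nearest points of $\Lambda$ to $\tau(y)$ and $\tau(y)s$ respectively. Nearest point projection to a quasiconvex subset of a hyperbolic space is coarsely Lipschitz. Hence $\alpha$ takes finitely many values on $Y\times S$.

Since $\Lambda$ is free and the unitary group of $\ell^2(\Lambda)$ is connected, there is a point-norm continuous path $\sigma_u$ from the trivial representation of $\Lambda$ on $\ell^2(\Lambda)$ to the regular one. The induced representations, in which $s$ acts by $\xi(y)\mapsto\sigma_u(\alpha(y,s))\xi(ys)$, form a point-norm continuous path because $\alpha$ has finite range. This path joins $\rho_0\otimes1$ to a copy of $\lambda_{\bar\G}$. Preceding it by the path $\rho_{(1-u)\omega}\otimes1$, we obtain a point-norm continuous path $(\pi_u)_{u\in[0,1]}$ of representations of $\G$ on a space $\mathcal K$, with $\pi_0=\rho_\omega\otimes1$ and $\pi_1\cong\lambda_{\bar\G}$.

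Let $E$ be the image of $C^*(\G)$ in $C([0,1],B(\mathcal K))\oplus\Pi(C^*(\G))$. Put
\[
\phi_v(f,x)=(f(\max(\cdot,v)),x),\qquad 0\le v\le1 .
\]
Then $\phi_0$ is injective. Since $\pi_1$ is weakly contained in $\Pi$, the algebra $\phi_1(E)$ is isomorphic to $\Pi(C^*(\G))$, which is residually finite dimensional. So $E$ is quasidiagonal. Take for $\Theta$ an infinite multiple of a faithful representation of $E$ that contains $\pi_0$.
\end{proof}

\begin{theorem}\label{matrix}
Suppose that $\bar\G$ is not virtually free, and that $\G$ is either residually finite or matricially stable. Then $\delta_\mat(\ep)\ge\sqrt\ep/4m$ for all $0<\ep\le1/2$.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{key} to $\bar\G$, generated by the image of $S$. We obtain cochains $A_n$ on $Y_n=\Lambda_n\backslash\bar\G$ with $\|dA_n\|\to0$, at distance at least $c$ from all $\bar\G$-cocycles.

Suppose that $\delta_\mat(\ep)<\delta=\sqrt\ep/4m$. Let $A$ be a finitely supported cochain on $Y_n$ with $\|dA\|<\ep$. Take $\Theta=\rho_0\oplus\Theta'$ and $P_k$ from Lemma~\ref{qd}, with $\omega=0$, and put $\rho=\rho_A\oplus\Theta'$. Each $\rho(s)-\Theta(s)$ has finite rank, so $\|[P_k,\rho(s)]\|\to0$.

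For large $k$, let $\rho_k(s)$ be the unitary part of $P_k\rho(s)P_k$. Then
\begin{equation}\label{compress}
\|\rho_k(w)-P_k\rho(w)P_k\|\to0\quad\text{for all }w\in\F .
\end{equation}
Thus the $\rho_k$ are finite dimensional and eventually have defect less than $\ep$. It follows that $A$ is correctable. By Lemma~\ref{linear}, the distance from $A_n$ to the $\G$-cocycles on $Y_n$ tends to $0$. This is a contradiction if $\G=\bar\G$.

If $\G$ is matricially stable, we reach the same contradiction by showing that every $\G$-cocycle $\omega$ on $Y_n$ is a $\bar\G$-cocycle. Let $w\in\F$ be trivial in $\bar\G$. By Mal'cev's theorem, $w$ is trivial in every finite dimensional representation of $\G$.

For $u\in\R$, apply Lemma~\ref{qd} to $u\omega$, and compress $\Theta$ as in \eqref{compress}. The compressions $\rho_k$ have defect tending to $0$. By stability $\dist(\rho_k)\to0$, and so $\|\rho_k(w)-1\|\to0$. Hence $\Theta(w)=1$, which gives $e^{iu\omega(y,w)}=1$ for all $y$. As $u$ is arbitrary, $\omega(y,w)=0$.
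\end{proof}

\begin{proof}[Proof of Theorems~\ref{A} and~\ref{B}(2)]
Theorem~\ref{A} follows from Proposition~\ref{vf} and Theorem~\ref{matrix}.

The function $\delta_\mat$ is nondecreasing. So the hypothesis of Theorem~\ref{B}(2) implies that $\G$ is matricially stable, and Theorem~\ref{matrix} shows that $\bar\G$ is virtually free. Finally, a finitely generated MF group that is matricially stable is residually finite \cite[Section 2.2]{ESS}.
\end{proof}

\end{document}
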